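\documentclass{amsart}
\usepackage{amssymb}

\def\bR{\mathbf{R}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cJ{\mathcal{J}}
\def\cQ{\mathcal{Q}}
\def\cT{\mathcal{T}}
\def\cU{\mathcal{U}}
\def\cV{\mathcal{V}}
\def\eps{\epsilon}
\def\ka{\kappa}
\def\L{\Lambda}
\def\d{\partial}
\def\grad{\nabla}
\def\indc{\mathbf{1}}
\def\vv{\langle v\rangle}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\lb}{\label}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}

\begin{document}

\title[Shock profiles of arbitrary strength]{Shock profiles of arbitrary strength\\ for the Landau equation\\ with Maxwellian molecules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35Q20, 35C07, 76L05, 35H10, 35B65}
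\keywords{Shock profiles, Landau equation, Hypoellipticity, Velocity averaging, De Giorgi method}

\begin{abstract}
We prove that every compressive shock of the Euler equations for a monatomic gas, whatever its Mach number, is resolved by a smooth positive traveling wave of the Landau equation with Maxwellian molecules. Earlier constructions for the Boltzmann and Landau equations concern weak shocks. The profile is a limit of solutions in a slab, held in place by prescribing a flux of relative entropy. The pointwise bounds come from De Giorgi's method combined with velocity averaging, in a form that requires only an $L^2$ bound on the ellipticity ratio. That bound is supplied by the H theorem.
\end{abstract}

\maketitle

\section{The Landau shock problem}

In this paper we use De Giorgi's method to construct kinetic shock profiles of large amplitude. In the Euler equations a shock is a discontinuity, which a finer description of the gas should resolve into a smooth traveling layer. For the Navier-Stokes equations, Gilbarg \cite{Gil} proved in 1951 that this layer exists for shocks of any strength. For the Boltzmann equation with cutoff, profiles of \emph{weak} shocks were constructed by Caflisch and Nicolaenko \cite{CN} in 1982. Their positivity is due to Liu and Yu \cite{LY}; see also M\'etivier and Zumbrun \cite{MZ}. Weak shocks were later treated by Wynter \cite{Wyn} for long range interactions, and by Albritton, Bedrossian and Novack \cite{ABN} for the Landau equation. All these constructions are perturbations of a Maxwellian. Large profiles are known for scalar kinetic models: see Golse \cite{Gol}. To our knowledge, the existence of profiles of arbitrary strength has remained open for every Boltzmann or Landau collision operator. We prove it for the Landau operator with Maxwellian molecules.

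In the frame of the shock, the profile $f\equiv f(x,v)\ge0$, with $x\in\bR$ and $v\in\bR^3$, solves
\be\lb{Landau}
v_1\d_xf=Q(f):=\Div\int_{\bR^3}a(v-w)\big(f(w)\grad f(v)-f(v)\grad f(w)\big)\,dw\,,
\ee
where $a(z):=|z|^2\Id-z\otimes z$. Throughout, $\grad$ and $\Div$ act on $v$, and $\vv:=(1+|v|^2)^{1/2}$. All distribution functions are axisymmetric: they depend on $v$ through $v_1$ and $v_2^2+v_3^2$ only. Set
$$
\rho:=\int f\,dv\,,\quad\rho u:=\int v_1f\,dv\,,\quad\xi:=v-ue_1\,,\quad p_i:=\int\xi_i^2f\,dv\,,\quad\rho_k:=\int|v|^kf\,dv\,,
$$
so that $p_2=p_3$. The coefficients
\be\lb{AB}
\begin{aligned}
A=A[f]&:=a*f=\rho\,a(\xi)+\operatorname{diag}(2p_2,p_1+p_2,p_1+p_2)\ge p_2\Id\,,\\
B=B[f]&:=-\Div A=2\rho\xi
\end{aligned}
\ee
are polynomials in $v$ and depend linearly on $f$ (see \cite{Vil}). One has $\Div B=6\rho$ and
$$
Q(f)=\Div(A\grad f+Bf)=A:\grad^2f+6\rho f\,.
$$

A \emph{solution} on a closed interval $I$ is a continuous function $f\ge0$ on $I\times\bR^3$ that is bounded by a Gaussian in $v$, has $\rho>0$ and $\grad f\in L^2_{loc}(I\times\bR^3)$, and satisfies (\ref{Landau}) in the sense of distributions. For test functions $\phi(x,v)$ of polynomial growth,
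\be\lb{Test}
\frac d{dx}\int v_1\phi f\,dv=\int fL\phi\,dv\,,\qquad L\phi:=v_1\d_x\phi+A:\grad^2\phi-2B\cdot\grad\phi\,.
\ee
In particular the fluxes
$$
\Phi[f]=(m,P,E):=\int v_1(1,v_1,|v|^2)f\,dv
$$
do not depend on $x$.

Since $v_1\d_xf$ is locally in $L^2_xH^{-1}_v$, the chain rule is justified by mollification in $x$. By continuity, the resulting identities hold up to the endpoints of $I$. Apply the chain rule to $(f+\delta)\ln(f+\delta)-\delta\ln\delta$, integrate in $v$, and let $\delta\to0$. This gives the H theorem
\be\lb{HThm}
\frac d{dx}\int v_1f\ln f\,dv=-D\,,\qquad D:=4\int A\grad\sqrt f\cdot\grad\sqrt f\,dv-6\rho^2\,.
\ee
As in Desvillettes and Villani \cite{DV}, we discard the term $\rho\,a(\xi)$ in $A$ and complete the squares. With
$$
I_i:=\int\Big(2\d_{v_i}\sqrt f+\frac{\rho\xi_i}{p_i}\sqrt f\Big)^2dv=4\int(\d_{v_i}\sqrt f)^2dv-\frac{\rho^2}{p_i}\,,
$$
we find that
\be\lb{Dissip}
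D\ge2\rho^2\frac{(p_1-p_2)^2}{p_1p_2}+p_2(I_1+I_2+I_3)\,.
\ee
Thus $D\ge0$, and $D=0$ only if $f(x,\cdot)$ is a Maxwellian $\rho(2\pi T)^{-3/2}e^{-|\xi|^2/2T}$.

The fluxes of this Maxwellian are $m=\rho u$, $P=mu+\rho T$ and $E=mu^2+5u\rho T$, so that $4mu^2-5Pu+E=0$. Hence each $\Phi$ in the open set
$$
\cU:=\{(m,P,E):\ m,P>0\,,\ \tfrac{16}{25}mE<P^2<mE\}
$$
is the flux of exactly two Maxwellians $M^\pm_\Phi$, given by
\be\lb{RH}
\frac{mu}P=\tfrac58\mp d\,,\qquad d:=\tfrac18\sqrt{25-16mE/P^2}\in(0,\tfrac38)\,.
\ee
These are the Rankine-Hugoniot relations. The states $M^-_\Phi$ are exactly the supersonic Maxwellians, those with $u>\sqrt{5T/3}$. We fix an arbitrary supersonic Maxwellian $M_-$, and set $M_+:=M^+_{\Phi[M_-]}$. The problem is to solve (\ref{Landau}) on $\bR$ with $f\to M_\pm$ as $x\to\pm\infty$.

The proof occupies three sections. Section 2 contains a pointwise estimate for steady Fokker-Planck equations with unbounded coefficients, Theorem \ref{T-Point}. Section 3 applies it to solutions of (\ref{Landau}) in a slab, and obtains bounds independent of the width of the slab, Theorem \ref{T-Slab}. Our main result, the existence of the profile, is Theorem \ref{T-Shock}, which opens section 4. We do not prove uniqueness or stability, and we do not treat other interactions, such as the Coulomb potential.

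The central idea is taken from Golse and Vasseur \cite{GV} (see also \cite{GIMV}): velocity averaging supplies the gain of integrability required by De Giorgi's iteration \cite{DeG}. Their estimate assumes uniform ellipticity, which is not known a priori inside a strong shock. Dietert and Hirsch \cite{DH} allow an unbounded ellipticity ratio, but need it to be more than square integrable. In the steady planar setting we reach $L^2$ by means of a multiplier that is odd in $v_1$, a device reminiscent of the trace theory of Baouendi and Grisvard \cite{BG}.

Three other ideas are borrowed. Truncating a traveling wave problem to a slab, with a normalization at the origin and a degree argument, comes from Berestycki, Nicolaenko and Scheurer \cite{BNS}. The use of the optical depth, and of entropy dissipation to control small values of $v_1$, appears in the work of Arkeryd and Nouri \cite{AN} on the Boltzmann equation in a slab. The flux of relative entropy is a standard tool in half-space problems \cite{BGS}.

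\section{The Pointwise Estimate}

This section concerns a linear equation, and $A$, $B$ need not be given by (\ref{AB}). The \emph{inflow boundary} of $[y_-,y_+]\times\bR^3$ is the set $\{y=y_-,\,v_1\ge0\}\cup\{y=y_+,\,v_1\le0\}$.

\begin{Thm}\lb{T-Point}
There are absolute constants $C,n\ge1$ for which the following holds.

Let $I$ be a compact interval of length at least $1$, let $(y_0,v_0)\in I\times\bR^3$ and $0<r\le1$, and set
$$
J:=I\cap[y_0-1,y_0+1]\,,\qquad\cQ:=J\times\{|v-v_0|\le2r\}\,.
$$
Let $A=A^T$ and $B$ be continuous on $\cQ$, together with their gradients in $v$. Assume that, for some $K\ge1$ and some function $\L\equiv\L(y)\ge1$, one has on $\cQ$
\be\lb{Hyp}
\begin{gathered}
A\ge\Id\,,\qquad|A|+|\Div A|+|B|+|\Div B|\le K\L\,,\qquad|B_1|\le K(1+\L|v_1|)\,,\\
|v|+\frac1r\le K\,,\qquad\int_J\L^2dy\le K\,.
\end{gathered}
\ee
Let $0\le f\in C(\cQ)$, with $\grad f\in L^2(\cQ)$, solve $v_1\d_yf=\Div(A\grad f+Bf)$. Let $f_{in}$ be the maximum of $f$ on the part of $\cQ$ lying on the inflow boundary of $I\times\bR^3$, with $f_{in}=0$ if this part is empty. Then
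$$
f(y_0,v_0)\le2f_{in}+CK^n\Big(\iint_\cQ\L f^2\,dv\,dy\Big)^{1/2}.
$$
\end{Thm}

The proof takes four steps. The second one is where the steady geometry is used.

\subsection{The Truncated Energy Identity}

Let $\ka>f_{in}$. For $j\ge0$, set
$$
\cQ_j:=\{(y,v)\in\cQ:\ |y-y_0|<\tfrac12(1+2^{-j})\,,\ |v-v_0|<r(1+2^{-j})\}\,,
$$
$$
f_j:=\big(f-(2-2^{-j})\ka\big)_+\,,\qquad N_j(y):=\L(y)\int f_j^2\indc_{\cQ_j}dv\,,\qquad U_j:=\int_JN_j\,dy\,.
$$
Fix $j$. In this section, $X\lesssim Y$ means that $X\le C(2^jK)^nY$ for some absolute constants $C,n$. Where $f_{j+1}>0$ one has $f_j\ge2^{-j-1}\ka$, so that
\be\lb{Level}
\ka\le f\lesssim f_j\quad\hbox{ on }\{f_{j+1}>0\}\,.
\ee

Let $0\le\eta\le1$ be a smooth function on $I\times\bR^3$, compactly supported in $\cQ_j$, equal to $1$ on $\cQ_{j+1}$, with $|\d_y\eta|+|\grad\eta|\lesssim1$. Set
$$
w:=\eta f_{j+1}\,,\qquad\cE(y):=\int A\grad w\cdot\grad w\,dv\,.
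$$
Let $\zeta\equiv\zeta(v_1)$ be smooth, with $|\zeta|\le K$ on $\cQ$. Multiply the equation by $\zeta\eta^2f_{j+1}$, and integrate the term containing $B\cdot\grad(f_{j+1}^2)$ by parts. This gives
\be\lb{Ident}
\begin{aligned}
\frac12\frac d{dy}\int v_1\zeta w^2dv&+\int\zeta A\grad w\cdot\grad w\,dv\\
&=-\int\zeta'\Big(w\,e_1\cdot A(\grad w-f_{j+1}\grad\eta)+\tfrac12B_1w^2\Big)dv+\mathcal R\,,
\end{aligned}
\ee
where
$$
\mathcal R=\int\zeta\Big(f_{j+1}^2\big(v_1\eta\d_y\eta+A\grad\eta\cdot\grad\eta-\tfrac12\Div(B\eta^2)\big)+\eta^2ff_{j+1}\Div B\Big)dv\,.
$$
By (\ref{Hyp}) and (\ref{Level}), $|\mathcal R|\lesssim N_j$.

Take $\zeta=1$ and integrate over $J$. The boundary terms on the left are nonnegative, because $w$ vanishes on the inflow boundary. Hence
\be\lb{Energy}
\int_J\cE\,dy\lesssim U_j\,.
\ee

\subsection{Averaging by an Odd Multiplier}

We first control the neighborhood of the plane $v_1=0$. The function $2\operatorname{sgn}(v_1)|v_1|^{1/2}$ is a primitive of $|v_1|^{-1/2}$, so that
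$$
\int|v_1|^{-1/2}A_{11}w^2dv=-2\int\operatorname{sgn}(v_1)|v_1|^{1/2}\Div(w^2Ae_1)\,dv\lesssim\cE+N_j\,.
$$
Here we have used that $2|w\,e_1\cdot A\grad w|\le A_{11}w^2+A\grad w\cdot\grad w$. Since $A_{11}\ge1$, the hypothesis on $B_1$ gives
$$
|v_1|^{-1/4}|B_1|\lesssim|v_1|^{-1/2}A_{11}+\L\,.
$$

Now take $\zeta=v_1(v_1^2+\delta^2)^{-1/8}$ in (\ref{Ident}), so that $|\zeta'|\le|v_1|^{-1/4}$. The Cauchy-Schwarz inequality for $A$ and the two preceding bounds show that
$$
\Big|\frac d{dy}\int v_1\zeta w^2dv\Big|\lesssim\cE+N_j\,,
$$
uniformly in $\delta$. Moreover $0\le\int v_1\zeta w^2dv\lesssim N_j$, and $|J|\ge1$. Using (\ref{Energy}) and letting $\delta\to0$, we obtain
\be\lb{Avg}
Z:=\sup_{y\in J}\int|v_1|^{7/4}w^2dv\lesssim U_j\,.
\ee
This estimate plays the role of the averaging lemma. The transport term controls the velocities away from $v_1=0$, and the diffusion will control the remaining ones.

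\subsection{The Gain of Integrability}

For each $\delta>0$, the Poincar\'e inequality in the variable $v_1$ gives
\be\lb{Poinc}
\int w^2dv\le C\delta^2\int|\d_{v_1}w|^2dv+C\int_{|v_1|\ge\delta}w^2dv\,.
\ee
The right-hand side is at most $C(\delta^2\cE+\delta^{-7/4}Z)$. Optimizing in $\delta$, we find that $\|w(y)\|_{L^2}^2\le CZ^{8/15}\cE^{7/15}$. On the other hand, $\|w(y)\|_{L^6}^2\le C\cE$ by the Sobolev inequality.

Interpolate between these two bounds with weights $\frac{25}{26}$ and $\frac1{26}$. With $p:=\frac{39}{19}$, this gives $\|w(y)\|^2_{L^p}\le CZ^{1-1/p}\cE^{1/p}$. By (\ref{Energy}) and (\ref{Avg}),
\be\lb{Gain}
\iint\L w^p\,dv\,dy\le CZ^{\frac{p-1}2}\int_J\L\,\cE^{1/2}dy\lesssim U_j^{p/2}\,.
\ee
The last inequality is the place where $\L\in L^2$ is needed.

\subsection{The Iteration on the Levels}

By H\"older's inequality, (\ref{Level}) and (\ref{Gain}),
$$
U_{j+1}\le\Big(\iint\L w^p\Big)^{2/p}\Big(\iint_{\cQ_j}\L\indc_{f_{j+1}>0}\Big)^{1/39}\le C(2^jK)^nU_j\Big(\frac{U_j}{\ka^2}\Big)^{1/39}.
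$$
If $CK^n(U_0/\ka^2)^{1/39}\le2^{-39n}$, induction shows that $U_j\le2^{-39nj}U_0$ for all $j$. Then $f\le2\ka$ on $\bigcap_j\cQ_j$, and in particular $f(y_0,v_0)\le2\ka$. Since $U_0\le\iint_\cQ\L f^2$, this proves Theorem \ref{T-Point}, after renaming $C$ and $n$.

\section{Uniform Bounds in a Slab}

We consider solutions of (\ref{Landau}) on $[-\ell,\ell]$ such that, for some $\lambda\ge1$,
\be\lb{BC}
f(-\ell,v)=M_-(v)\ \hbox{ for }v_1>0\,,\qquad f(\ell,v)=\lambda M_-(v)\ \hbox{ for }v_1<0\,.
\ee
The parameter $\lambda$ acts as a back pressure. The flux of entropy relative to $M_-$ is
$$
q[h]:=\int v_1H(h)\,dv\,,\qquad H(h):=h\ln\frac h{M_-}-h+M_-\ge0\,,
$$
and we write $q(x):=q[f(x,\cdot)]$. From now on, the positive constants $c$ and $C$ depend only on $M_-$, and on a moment order $k$ when one is present.

\begin{Thm}\lb{T-Slab}
There are $\eps,\ell_0>0$ and $\lambda_*>1$, depending only on $M_-$, for which the following holds. If $\ell\ge\ell_0$, and if $f$ is a solution on $[-\ell,\ell]$ satisfying (\ref{BC}) and $q(0)\ge-\eps$, then $\lambda<\lambda_*$, and
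$$
\rho\ge c\,,\qquad p_2\ge c\,,\qquad f\le C_k\vv^{-k}\ \hbox{ for all }k\ge0\,,
$$
everywhere in the slab.
\end{Thm}

We first locate the fluxes, then bound the moments on average, and finally check the hypotheses of Theorem \ref{T-Point}.

\subsection{The Flux of Relative Entropy}

The number $\eps$ is fixed by the next lemma.

\begin{Lem}\lb{L-Flux}
There are $\eps>0$ and a compact set $\cF\subset\cU$ with the following properties.
\begin{enumerate}
\item[(a)] For $\Phi\in\cF$, one has $q[M^+_\Phi]<-\eps$ and $q[M^-_\Phi]\ge0$, and the latter is an equality only if $M^-_\Phi=M_-$.
\item[(b)] If $h\ge0$ is bounded by a Gaussian, $h=M_-$ for $v_1>0$, and $q[h]\ge-\eps$, then $\Phi[h]\in\cF$.
\end{enumerate}
\end{Lem}

\begin{proof}
In this proof $\rho,u,T,m,d$ refer to $M_-$. Since $M_+$ and $M_-$ have the same fluxes, $q[M_+]=\int v_1(M_+\ln M_+-M_-\ln M_-)dv$. By (\ref{RH}), this equals $-\frac m2\sigma(d)$, where
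$$
\sigma(d):=5\ln\frac{5-8d}{5+8d}+3\ln\frac{3+8d}{3-8d}\,,\qquad\sigma'(d)=\frac{16}{1-\frac{64}9d^2}-\frac{16}{1-\frac{64}{25}d^2}>0\,.
$$
Hence $q[M_+]<0$.

The Maxwellians close to $M_-$ are the functions $M_-e^\varphi$, with
$$
\varphi=\alpha_0+\alpha_1\xi_1/\sqrt T+\alpha_2(|\xi|^2/T-3)
$$
and $\alpha$ small. One has
$$
q[M_-e^\varphi]=\tfrac12\rho\Big(u(\alpha_0^2+\alpha_1^2+6\alpha_2^2)+2\sqrt T\alpha_1(\alpha_0+2\alpha_2)\Big)+O(|\alpha|^3)\,.
$$
The quadratic form is positive definite, because $(\alpha_0+2\alpha_2)^2\le\frac53(\alpha_0^2+6\alpha_2^2)$ and $u>\sqrt{5T/3}$. Thus (a) holds if $\cF$ is a small closed ball centered at $\Phi[M_-]$ and $\eps$ is small.

For $h$ as in (b), $\int_{v_1<0}|v_1|H(h)dv=-q[h]\le\eps$. Multiply the convexity inequality
$$
\varphi(h-M_-)\le H(h)+M_-(e^\varphi-1-\varphi)
$$
by $|v_1|$ and integrate over $v_1<0$, with $\varphi=\pm\sqrt\eps\,\psi$ and $\psi\in\{1,v_1,|v|^2\}$. This gives $|\Phi[h]-\Phi[M_-]|\le C\sqrt\eps$ for small $\eps$, and (b) follows upon decreasing $\eps$.
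\end{proof}

Let $f$ be as in Theorem \ref{T-Slab}. By (\ref{HThm}) and the conservation of the fluxes, $q'=-D\le0$. By (\ref{BC}), $q(-\ell)\le0$. Hence $-\eps\le q(-\ell)\le0$, and $\Phi[f]\in\cF$ by Lemma \ref{L-Flux}. Therefore $m$, $P$, $E$ and $mE-P^2$ lie between two positive constants. Since $m^2\le\rho P$ and $P=mu+p_1$,
\be\lb{Basic}
\rho\ge c\,,\qquad0<u\le C\,,\qquad p_1\le P\le C\,,\qquad\rho_2=P+2p_2\,.
\ee
At $x=\ell$ one has $\lambda\int_{v_1<0}v_1^2M_-dv\le P$, which gives $\lambda<\lambda_*$. Consequently
\be\lb{TotalD}
\int_{-\ell}^\ell D\,dx=q(-\ell)-q(\ell)\le\int_{v_1<0}|v_1|H(\lambda M_-)\,dv\le C\,.
\ee

By (\ref{Dissip}),
\be\lb{Aniso}
D\ge\tfrac12\rho^2\max\Big(\frac{p_1}{p_2},\frac{p_2}{p_1}\Big)\quad\hbox{ whenever }\ \frac{p_2}{p_1}\notin(\tfrac12,2)\,.
\ee
In particular $p_2\le2P+2PD/\rho^2$ everywhere, so that
\be\lb{Hot}
p_2\le2P+CD\,,\qquad\rho p_2\le C(\rho+D)\,.
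\ee

\subsection{A Lyapunov Function}

Let $s(x):=\int_0^x\rho\,dx'$ be the optical depth. We take $\ell_0$ so large that $s(\ell)-s(-\ell)\ge2$.

\begin{Lem}\lb{L-Mom}
For each $k\ge3$, each $s_0\in\bR$ and each $x\in[-\ell,\ell]$,
$$
\int_{|s-s_0|\le1}\rho\rho_k\,dx'\le C\,,\qquad W(x):=\int v_1^2|v|^2f(x,v)\,dv\le C\,.
$$
\end{Lem}

\begin{proof}
Fast particles are slowed down at the rate $\rho$, and heated at a rate of order $(1+p_2)/|v|^2$, where $p_2$ is not yet known to be bounded. We therefore add two correctors to the weight $|v|^k$. Set $r:=|v|$, $\mu:=v_1/r$, and
$$
g:=\frac{r^{k+2}}{r^2+(s(x)-s_0)^2}\,,\qquad\psi(\mu):=\sqrt{\mu^2+\delta^2}\,,\qquad\Xi(x):=\int_{-\ell}^xD\,dx'\le C\,,
$$
$$
\phi:=g\,\Big(1-\tau\psi(\mu)-N\Xi\,\frac{v_1}{r^4}\Big)\,.
$$
The parameters $\tau\le\frac18$, $\delta\le\frac12$ and $N$ will be chosen below. We work in a region $r\ge R\ge1$ where $\frac12g\le\phi\le2g$. Until the parameters are chosen, constants do not depend on them. Note that
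$$
r\d_rg\ge kg\,,\qquad|\grad g|\le Cg/r\,,\qquad|\grad^2g|\le Cg/r^2\,,\qquad|v_1\d_xg|\le\rho g\,.
$$

Write $L=v_1\d_x+L_0$. The transport term satisfies
$$
v_1\d_x\phi\le2\rho g-ND\mu^2g/r^2\,.
$$
The function $g$ is radial, $\Tr a(\xi)=2|\xi|^2$, and $a(\xi)v\cdot v\le u^2r^2$. Hence (\ref{AB}) and (\ref{Basic}) give
$$
L_0g\le\rho g\,(-2k+C/r)+C(1+p_2)g/r^2\,.
$$

Next, $|A|\le C(\rho r^2+1+p_2)$ and $|B|\le C\rho r$, while $|\psi|\le2$ and $|\psi'|\le1$. Therefore
$$
-L_0(g\psi)\le Cg\Big(\rho+\frac{1+p_2}{r^2}\Big)-g\psi''A\grad\mu\cdot\grad\mu\,,\qquad|L_0(gv_1r^{-4})|\le\frac{Cg}{r^3}\Big(\rho+\frac{1+p_2}{r^2}\Big).
$$
One has $\psi''\ge0$ everywhere. For $|\mu|\le\delta$ one has $\psi''\ge1/(3\delta)$ and
$$
A\grad\mu\cdot\grad\mu\ge2p_2(1-\mu^2)^2/r^2\ge p_2/r^2\,.
$$
Adding these bounds, we find a constant $C_1$ such that, if $R^3\ge N$,
$$
\begin{aligned}
\frac{L\phi}g\le{}&\rho\Big(2-2k+C_1\tau+\frac{C_1}r+\frac{C_1N}{r^3}\Big)\\
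&+\frac1{r^2}\Big(C_1(1+p_2)-\frac{\tau p_2}{3\delta}\indc_{|\mu|\le\delta}-N\delta^2D\,\indc_{|\mu|>\delta}\Big).
\end{aligned}
$$

Choose $\tau\le1/C_1$, then $\delta\le\tau/(3C_1)$. By (\ref{Hot}), one can then choose $N$ so that $N\delta^2D\ge C_1(p_2-2P)$. The second parenthesis is now at most $C_1(1+2P)$. Since $k\ge3$ and $\rho\ge c$, we can finally choose $R$ so that $L\phi\le-\rho g$ for $r\ge R$.

Let $0\le\chi\le1$ be smooth and radial, equal to $0$ for $r\le R$ and to $1$ for $r\ge2R$. Then
$$
L(\chi\phi)\le-\chi\rho g+C\frac{\rho+p_2}{1+(s-s_0)^2}\indc_{R\le r\le2R}\,.
$$
By (\ref{Basic}) and (\ref{Hot}),
$$
(\rho+p_2)\int_{R\le r\le2R}f\,dv\le\rho\rho_2+p_2\rho\le C(\rho+D)\,.
$$
Integrate (\ref{Test}) over the slab with the test function $\chi\phi$. Since $0\le\chi\phi\le2|v|^k$, the boundary terms are bounded below by $-C$, in view of (\ref{BC}). Using (\ref{TotalD}), we obtain
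$$
\iint\chi\rho gf\,dv\,dx\le C+C\int_{-\ell}^\ell\frac{\rho+D}{1+(s-s_0)^2}\,dx\le C\,.
$$
For $|s-s_0|\le1$ and $r\ge1$ one has $g\ge\frac12r^k$. The velocities $r\le2R$ contribute at most $C\rho\rho_2\le C(\rho+D)$ to $\rho\rho_k$. This proves the first estimate.

Now apply (\ref{Test}) with $\phi=v_1|v|^2$. The right-hand side is the integral of $f(v)f(w)$ against a homogeneous cubic polynomial, so that $|W'|\le C\rho\rho_3$. Also $W\le\rho_4$. By the first estimate, both the mean in $s$ and the oscillation of $W$ are bounded on every interval of unit optical length. Hence $W\le C$.
\end{proof}

\subsection{The Ellipticity Ratio}

The next lemma explains why the exponent $2$ appears in Theorem \ref{T-Point}.

\begin{Lem}\lb{L-Ratio}
Almost everywhere on $[-\ell,\ell]$, one has
$$
\rho^2+\frac{(\rho+p_2)^2}{p_2}\le C(1+D)\,.
$$
\end{Lem}

\begin{proof}
With the heat flux $\omega:=\int\xi_1|\xi|^2f\,dv$, one has
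\be\lb{Heat}
E=mu^2+u(3p_1+2p_2)+\omega\,.
\ee
Assume for the moment that $p_2\le2P$. By (\ref{Basic}) and Lemma \ref{L-Mom},
\be\lb{Wc}
\int\xi_1^2|\xi|^2f\,dv\le4(W+2u^2\rho_2+mu^3)\le C\,,
\ee
so that $|\omega|\le C(p_1+p_2)^{1/2}$. Since $P=mu+p_1$, it follows that
$$
c\le mE-P^2\le C(p_1+p_2)^{1/2}\,.
$$
Thus $p_1+p_2\ge c$, and this is also true if $p_2>2P$. We distinguish three cases.

If $p_2\ge2p_1$, then $p_2\ge c$. By (\ref{Aniso}), $D\ge c\rho^2p_2\ge c(\rho^2+p_2)$, and the claim follows.

If $p_1\ge2p_2$, then $p_1\ge c$ and $p_2\le C$. By (\ref{Aniso}), $D\ge c\rho^2/p_2$, and the claim follows.

In the remaining case $c\le p_1,p_2\le2P$, and it suffices to prove that $\rho^2\le C(1+D)$. If $\rho$ is large, then $u=m/\rho$ is small, and $\omega\ge E/2$ by (\ref{Heat}). Consider the vector field with components $Y_i:=p_i\xi_1\xi_i$. Its divergence is a multiple of $\xi_1$, so that
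$$
\sum_{i=1}^3\int\Big(\d_{v_i}f+\frac{\rho\xi_i}{p_i}f\Big)Y_i\,dv=\rho\omega\,.
$$
The Cauchy-Schwarz inequality, (\ref{Wc}) and (\ref{Dissip}) give $\rho^2\omega^2\le C(I_1+I_2+I_3)\le CD$.
\end{proof}

Let $J\subset[-\ell,\ell]$ be an interval of length $1$. By Lemma \ref{L-Ratio} and (\ref{TotalD}),
\be\lb{UnitInt}
\int_J\Big(\rho^2+\frac{(\rho+p_2)^2}{p_2}+p_2+\frac1{p_2}\Big)dx\le C\,.
\ee
In particular $J$ has bounded optical length. Since $p_2\rho_k\le\rho_2\rho_k\le\rho\rho_{k+2}$, Lemma \ref{L-Mom}, (\ref{Hot}) and (\ref{UnitInt}) imply that, for every $k$,
\be\lb{L1Mom}
\int_J(\rho+p_2)\int\vv^kf\,dv\,dx\le C\,.
\ee

\subsection{Applying the Pointwise Estimate}

Set $y:=\int_0^xp_2\,dx'$. By (\ref{UnitInt}), every $x$-interval of length $1$ has $y$-length at least $c$. Hence every $y$-interval of length $2$ has bounded $x$-length. After increasing $\ell_0$, the slab has $y$-length at least $1$. In this variable,
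$$
v_1\d_yf=\Div(\tilde A\grad f+\tilde Bf)\,,\qquad\tilde A:=\frac A{p_2}\ge\Id\,,\qquad\tilde B:=\frac B{p_2}\,.
$$
With $\L:=(\rho+p_2)/p_2$, one has
$$
|\tilde A|+|\Div\tilde A|+|\tilde B|+|\Div\tilde B|\le C\vv^2\L\,,\qquad|\tilde B_1|\le2\L|v_1|+\frac{2m}{p_2}\,.
$$
Moreover, (\ref{UnitInt}) and (\ref{L1Mom}) bound $\int\L^2dy$ and $\iint\L\vv^kf\,dv\,dy$ on every $y$-interval of length $2$. Only the term $2m/p_2$ prevents a direct use of Theorem \ref{T-Point}. We therefore use the theorem twice.

First let $v_0\cdot e_1\neq0$, and take $r:=\frac14\min(1,|v_0\cdot e_1|)$. On $\cQ$ one has $|v_1|\ge2r$, so that (\ref{Hyp}) holds with $K=C\langle v_0\rangle^2/r$. Let
$$
S:=\sup\,\min(1,|v_1|)^{2n}f<\infty\,,
$$
where $n$ is given by Theorem \ref{T-Point}. Then $\iint_\cQ\L f^2\le CSr^{-2n}\langle v_0\rangle^{-4n}$, and the theorem gives $r^{2n}f(y_0,v_0)\le C+CS^{1/2}$. Taking the supremum in $(y_0,v_0)$, we conclude that $S\le C$.

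This forces $p_2\ge c$. Indeed, suppose that $p_2\le1$ at some point, and let $\delta<1<R$. For each $\varrho>0$,
$$
\int_{\delta\le|v_1|\le R}f\,dv\le C\delta^{-2n}R\varrho^2+2p_2/\varrho^2\,,
$$
and we choose $\varrho=p_2^{1/4}$. Splitting the integral that defines $E$ at $|v_1|=\delta$ and $|v_1|=R$, we get
$$
c\le E\le\delta\rho_2+W/R+C_{\delta,R}\,p_2^{1/2}\,.
$$
Taking $\delta$ small and $R$ large proves the claim.

Now (\ref{Hyp}) holds at every $v_0$, with $r=1$ and $K=C\langle v_0\rangle^2$. For every $k$, Theorem \ref{T-Point} and (\ref{L1Mom}) give
$$
f(y_0,v_0)\le C\big(1+(\sup f)^{1/2}\big)\langle v_0\rangle^{-k}\,.
$$
The case $k=0$ shows that $\sup f\le C$, and the other values of $k$ complete the proof of Theorem \ref{T-Slab}.

\section{The Existence of the Profile}

We can now state and prove our main result.

\begin{Thm}\lb{T-Shock}
Let $M_-$ be any supersonic Maxwellian, and let $M_+$ be the Maxwellian related to it by the Rankine-Hugoniot conditions. There are $\beta,C>0$ and a solution $f\in C^\infty(\bR\times\bR^3)$ of the Landau equation (\ref{Landau}) such that $0<f\le Ce^{-\beta|v|^2}$ and
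$$
\sup_{v\in\bR^3}e^{\beta|v|^2/2}|f(x,v)-M_\pm(v)|\to0\quad\hbox{ as }x\to\pm\infty\,.
$$
\end{Thm}

Up to a rotation and a Galilean transformation, this covers every compressive planar shock of a monatomic gas.

We shall use the following known estimate, stated here for steady solutions depending on one space variable. Let $A$ be measurable, symmetric, bounded and uniformly elliptic, and let $B$ and $S$ be bounded, on $(-\ell,\ell)\times\{|v|<2R\}$. Let $f$, with $f,\grad f\in L^2$, be a weak solution of
$$
v_1\d_xf=\Div(A\grad f)+B\cdot\grad f+S
$$
in this set.
\begin{enumerate}
\item[(H1)] The function $f$ is H\"older continuous on compact subsets, with a norm at most $C(\|f\|_{L^2}+\|S\|_{L^\infty})$. The exponent and the constant depend only on the sets and on the bounds for $A$ and $B$. See \cite{GV} and Theorem 3 in the arXiv version of \cite{GIMV}.
\item[(H2)] If $f$ takes smooth inflow data $f_b$ in the weak sense, the same estimate holds on $[-\ell,\ell]\times\{|v|\le R\}$, with $\|f_b\|_{C^1}$ added to the right-hand side. See Silvestre \cite{Sil} and Zhu \cite{Zhu}.
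\end{enumerate}

\subsection{The Linear Problem}

By Theorem \ref{T-Slab}, there is $\Gamma>1$ such that $M_-$, and all the solutions considered in that theorem, satisfy at each $x$
\be\lb{Adm}
\rho>1/\Gamma\,,\qquad p_2>1/\Gamma\,,\qquad\rho+\rho_2<\Gamma\,.
\ee
We call \emph{admissible} any continuous function $h\ge0$ on $[-\ell,\ell]\times\bR^3$ that is bounded by a Gaussian and satisfies (\ref{Adm}) with nonstrict inequalities. For such $h$, the matrix $A=A[h]$ satisfies
$$
A\ge\Id/\Gamma\,,\qquad|A|\le C\vv^2\,,\qquad\Tr A\ge c\vv^2\,,\qquad Av\cdot v\le\Gamma|v|^2\,.
$$
Fix $\beta>0$ so small that $G:=e^{-\beta|v|^2}$ satisfies $M_-\le CG$ and, for all admissible $h$,
\be\lb{Barrier}
-A:\grad^2G=(2\beta\Tr A-4\beta^2Av\cdot v)\,G\ge c\vv^2G\,.
\ee

\begin{Lem}\lb{L-Lin}
Let $h$ be admissible, let $\lambda\in[1,\lambda_*]$, and let $S$ be axisymmetric with $|S|\le\sigma\vv^2G$. The equation
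$$
v_1\d_xf-A[h]:\grad^2f=S\,,
$$
with the boundary conditions (\ref{BC}), has a unique continuous weak solution such that $f\in L^2$ and $\grad f\in L^2_{loc}([-\ell,\ell]\times\bR^3)$. It is axisymmetric, it is nonnegative if $S\ge0$, and
$$
|f|\le C(1+\sigma)G\,,
$$
with $C$ independent of $\ell$. On each compact subset of $[-\ell,\ell]\times\bR^3$, a H\"older norm of $f$ and the $L^2$ norm of $\grad f$ are bounded in terms of $\sigma$ and $\ell$.
\end{Lem}

\begin{proof}
One has $A:\grad^2f=\Div(A\grad f)+B\cdot\grad f$. Let $\varphi\in C_c^\infty([-\ell,\ell]\times\bR^3)$ vanish on the outflow boundary, and set
$$
\mathfrak b(f,\varphi):=\iint\big(-fv_1\d_x\varphi+A\grad f\cdot\grad\varphi-\varphi B\cdot\grad f\big)\,dv\,dx\,.
$$
Since $\Div B=6\rho$,
$$
\mathfrak b(\varphi,\varphi)=\tfrac12\int_{\rm inflow}|v_1|\varphi^2dv+\iint(A\grad\varphi\cdot\grad\varphi+3\rho\varphi^2)\,dv\,dx\,.
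$$
The functional $\varphi\mapsto\iint S\varphi+\int_{\rm inflow}|v_1|f_b\varphi$, where $f_b$ denotes the data (\ref{BC}), is bounded by a multiple of $\mathfrak b(\varphi,\varphi)^{1/2}$. Lions' representation theorem \cite[Chapter III]{Lio} therefore provides a weak solution with $f,\grad f\in L^2$. It is continuous up to the boundary by (H2).

A comparison principle holds in this class. Let $w$ be the positive part of the difference between a subsolution and a supersolution, and assume that $w$ vanishes on the inflow boundary. Test with $w\chi(v/R)^2$, where $\chi$ is a cutoff equal to $1$ on the unit ball. Since $|A|\le C\vv^2$ and $|B|\le C\vv$,
$$
\iint_{|v|\le R}w^2\le C\iint_{|v|\ge R}w^2\to0\quad\hbox{ as }R\to\infty\,.
$$
This gives uniqueness, and hence axisymmetry. It also gives positivity and, by (\ref{Barrier}), the Gaussian bound. The last assertion follows from (H2) and the local energy estimate.
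\end{proof}

Let $f$ be as in Theorem \ref{T-Slab}, and assume that $\sigma_0:=\sup f/G$ is finite. Since $f$ is bounded by a constant, for every $R\ge1$ one has
$$
6\rho f\le(C_R+C\sigma_0R^{-2})\vv^2G\,.
$$
Lemma \ref{L-Lin}, with $R$ large, then shows that
\be\lb{Gauss}
f\le C_2G\,,
\ee
where $C_2$ depends only on $M_-$. We may assume that $M_-\le C_2G$ as well.

\subsection{Pinning the Shock}

\begin{Lem}\lb{L-Pin}
For each $\ell\ge\ell_0$ there are $\lambda\ge1$ and a solution on $[-\ell,\ell]$ satisfying (\ref{BC}), (\ref{Gauss}) and $q(0)=-\eps$.
\end{Lem}

\begin{proof}
Let $X$ be the Banach space of continuous axisymmetric functions on $[-\ell,\ell]\times\bR^3$ with finite norm $\|h\|:=\sup|h|/(\vv G)$. Consider the bounded open set
$$
\cV:=\{h\in X:\ \|h\|<2C_2\,,\ \ h_+\hbox{ satisfies (\ref{Adm}) at each }x\,,\ \ q[h_+(0,\cdot)]>-\eps\}\,,
$$
which contains $M_-$. For $\theta\in[0,1]$, $\lambda\in[1,\lambda_*]$ and $h\in\overline\cV$, the function $h_\theta:=\theta h_++(1-\theta)M_-$ is admissible. Let $\cT_{\theta,\lambda}h$ be the solution, given by Lemma \ref{L-Lin}, of
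$$
v_1\d_xf-A[h_\theta]:\grad^2f=6\rho[h_\theta]\,h_\theta
$$
with the boundary conditions (\ref{BC}).

The functions $\cT_{\theta,\lambda}h$ are nonnegative, bounded by $CG$, and equicontinuous on compact sets. They therefore lie in a compact subset of $X$. By the bound on their gradients and by uniqueness, they depend continuously on $(\theta,\lambda,h)$.

Suppose that the lemma is false. We claim that there is no fixed point on $\d\cV$ along the path that goes from $(\theta,\lambda)=(0,1)$ to $(1,1)$, and then to $(1,\lambda_*)$.

Let $f\in\overline\cV$ be a fixed point with $\theta<1$ and $\lambda=1$. Since $A$ and $B$ are linear, and $B[M_-]=-A[M_-]\grad\ln M_-$,
$$
v_1\d_xf=\theta Q(f)+(1-\theta)\Div\Big(M_-A[M_-]\grad\frac f{M_-}\Big)+6(1-\theta)\rho[h_\theta](M_--f)\,.
$$
Multiply by $\ln(f/M_-)$, with the regularization used for (\ref{HThm}). The first two terms on the right contribute nonpositive integrals, so that
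$$
q(\ell)-q(-\ell)\le-6(1-\theta)\iint\rho[h_\theta](f-M_-)\ln\frac f{M_-}\,dv\,dx\,.
$$
For $\lambda=1$, (\ref{BC}) implies that $q(-\ell)\le0\le q(\ell)$. Hence $f=M_-\in\cV$.

Let now $f\in\overline\cV$ be a fixed point with $\theta=1$. It is a solution of (\ref{Landau}) and (\ref{BC}) with $q(0)\ge-\eps$. By Theorem \ref{T-Slab}, $\lambda<\lambda_*$, and $f$ satisfies (\ref{Adm}) and (\ref{Gauss}). By our assumption, $q(0)\ne-\eps$. Hence $f\in\cV$, and the claim is proved.

The Leray-Schauder degree of $\Id-\cT_{\theta,\lambda}$ on $\cV$ is thus constant along the path. It equals $1$ at the starting point, because $\cT_{0,1}$ is the constant map with value $M_-$. It equals $0$ at the end, because $\cT_{1,\lambda_*}$ has no fixed point. This is a contradiction.
\end{proof}

\subsection{Removing the Walls}

The solutions given by Lemma \ref{L-Pin} satisfy (\ref{Adm}) and (\ref{Gauss}) uniformly in $\ell$. By (H1) and the local energy estimate, applied on unit intervals, they are locally equicontinuous and their gradients are locally bounded in $L^2$. A subsequence therefore converges locally uniformly, as $\ell\to\infty$, to a solution $f$ on $\bR$. The Gaussian bound allows us to pass to the limit in all velocity integrals. Thus
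$$
\Phi:=\Phi[f]\in\cF\,,\qquad q\le0\,,\qquad q(0)=-\eps\,.
$$
The function $q$ is bounded and nonincreasing, so it has limits $q_\pm$ at $\pm\infty$, and
$$
q_+\le-\eps\le q_-\le0\,.
$$

Let $x_j\to\pm\infty$. By the same compactness argument, a subsequence of the translates $f(\cdot+x_j,\cdot)$ converges to a solution $g$ with flux $\Phi$ and with $q[g(x,\cdot)]=q_\pm$ for all $x$. The entropy dissipation of $g$ vanishes. By (\ref{Dissip}) and continuity, $g$ is identically equal to $M^-_\Phi$ or to $M^+_\Phi$.

We now use Lemma \ref{L-Flux}(a). Since $q_-\ge-\eps$, the limit at $-\infty$ cannot be $M^+_\Phi$, so it is $M^-_\Phi$. Since $q_-\le0$, it follows that $M^-_\Phi=M_-$, and hence $M^+_\Phi=M_+$. Since $q_+<0$, the limit at $+\infty$ cannot be $M_-$, so it is $M_+$. These limits do not depend on the subsequence. Together with (\ref{Gauss}), this proves the convergence asserted in Theorem \ref{T-Shock}.

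\subsection{Smoothness and Positivity}

The moments of $f$ belong to $C^{1/3}(\bR)$. Indeed, let $\psi$ be a polynomial, and let $\chi$ be smooth, equal to $0$ near $0$ and to $1$ outside $[-1,1]$. Then $\int\psi f\,dv$ differs by $O(\delta)$ from $\int\psi\chi(v_1/\delta)f\,dv$. By (\ref{Test}) with $\phi=\psi\chi(v_1/\delta)/v_1$, the latter has derivative $O(\delta^{-2})$. It remains to choose $\delta=|x-x'|^{1/3}$.

To go further we use the following linear estimate on $\bR\times\bR^3$. Assume that $\Id/\Gamma\le\hat A\le C\vv^2\Id$, that $\grad g\in L^2_{loc}$, and that
$$
v_1\d_xg=\Div(\hat A\grad g+S_1)+S_0\,.
$$
Then, for each $k\ge0$,
\be\lb{Hypo}
\|\vv^k\grad g\|_{L^2}+\|\vv^k|D_x|^{1/3}g\|_{L^2}\le C\|\vv^{k+4}(g,S_0,S_1)\|_{L^2}\,.
\ee
The first term is controlled by the weighted energy estimate. The second is Bouchut's averaging estimate \cite{Bou}. In the present setting it follows by taking the Fourier transform $\hat g(\nu,v)$ in $x$, multiplying by $\vv^{2k}\overline{\hat g}\,v_1/(v_1^2+\delta^2)$ with $\delta=\langle\nu\rangle^{-1/3}$, and using (\ref{Poinc}).

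Let $\cH^\tau$ be the space of functions $g$ such that $\vv^kg\in H^\tau_{loc}(\bR_x;L^2_v)$ for every $k$. We prove by induction the statement
$$
(\mathrm P_\tau)\qquad\grad f\in\cH^\tau\quad\hbox{ and }\quad f\in\cH^{\tau+1/3}\,.
$$
Let $\chi_1,\chi_2\in C_c^\infty(\bR)$ take values in $[0,1]$, with $\chi_2=1$ on the support of $\chi_1$. Set
$$
\hat A:=\chi_2A+(1-\chi_2)\Id\,,\qquad\hat B:=\chi_2B\,,\qquad\cJ:=\langle D_x\rangle^\tau\langle\delta D_x\rangle^{-\tau}\,,\quad0<\delta\le1\,.
$$
The function $g:=\cJ(\chi_1f)$ solves the linear equation above, with
$$
S_0=\cJ(v_1\chi_1'f)\,,\qquad S_1=[\cJ,\hat A]\grad(\chi_1f)+[\cJ,\hat B]\chi_1f+\hat Bg\,.
$$
The case $\tau=0$ gives $(\mathrm P_0)$.

Recall that $A$ and $B$ are polynomials in $v$ whose coefficients are moments of $f$. For a function $\alpha\equiv\alpha(x)$, the following bounds hold uniformly in $\delta$:
$$
\begin{aligned}
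\|[\cJ,\alpha]w\|_{L^2}&\le C\|\alpha\|_{C^{1/3}}\|w\|_{L^2}&&\hbox{ if }\tau=\tfrac3{10}\,,\\
\|[\cJ,\alpha]w\|_{L^2}&\le C\|\alpha\|_{H^\sigma}\|w\|_{H^{\tau-1/10}}&&\hbox{ if }\tfrac1{10}\le\tau\le\sigma\hbox{ and }\sigma>\tfrac35\,.
\end{aligned}
$$
The first holds because, away from the origin, the kernel of $\cJ$ is $O(|x|^{-1-\tau})$. For the second, the symbol $j$ of $\cJ$ satisfies
$$
|j(\nu)-j(\nu')|\le C\big(\langle\nu-\nu'\rangle^\tau+\langle\nu-\nu'\rangle^{1/10}\langle\nu'\rangle^{\tau-1/10}\big)\,,
$$
and $H^{s_1}\cdot H^{s_2}\subset L^2(\bR)$ whenever $s_1,s_2\ge0$ and $s_1+s_2>\frac12$.

Insert these bounds in (\ref{Hypo}) and let $\delta\to0$. The first shows that $(\mathrm P_0)$ implies $(\mathrm P_{3/10})$. If $(\mathrm P_\tau)$ holds with $\tau\ge\frac3{10}$, the moments belong to $H^\sigma_{loc}$ with $\sigma=\tau+\frac13>\frac35$, and the second bound gives $(\mathrm P_{\tau+1/10})$. Hence $A$ and $B$ are smooth.

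Since $A>0$ and $[\d_{v_1},v_1\d_x]=\d_x$, H\"ormander's theorem \cite{Hor} shows that $f\in C^\infty(\bR\times\bR^3)$. Finally, $A:\grad^2f-v_1\d_xf=-6\rho f\le0$. By Bony's strong maximum principle \cite{Bon}, a zero of $f$ propagates along the directions of diffusion. If $f(x_0,v_0)=0$, then $f(x_0,\cdot)$ vanishes identically, which contradicts $\rho(x_0)>0$. Thus $f>0$, and Theorem \ref{T-Shock} is proved.

\end{document}
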